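\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\HP{\mathbb{H}P}
\newcommand\D{\mathcal{D}}
\newcommand\reg{\mathsf{R}}
\newcommand\Ric{\mathrm{Ric}}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\e{\epsilon}
\newcommand\an[1]{\langle #1\rangle}

\title{Positive Ricci curvature in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Crowley and Wraith constructed Ricci positive metrics on $(2k{-}2)$-connected, $(2k{-}1)$-parallelisable $(4k{-}1)$-manifolds, up to connected sum with a homotopy sphere. Keeping their tangential hypothesis, we lower the connectivity required of an $n$-manifold from about $n/2$ to $n/3+O(\log n)$. For stably parallelisable manifolds, connectivity $n/3+2$ suffices. The results apply in all residue classes of $n$, and follow from a theorem on boundaries of handlebodies with handles above the middle dimension.
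\end{abstract}

\maketitle

\section{Introduction}

This paper combines constructions of Ricci positive metrics with the theory of double points in the metastable range. The results are stated in Section~\ref{main}, and compared with earlier work in Section~\ref{background}. Manifolds are smooth and compact unless the context says otherwise.

\subsection{Main results}\label{main}

A manifold is \emph{$j$-parallelisable} if its tangent bundle is trivial over a $j$-skeleton. Crowley and Wraith \cite[Theorem A]{CW1} proved that a closed $(2k{-}2)$-connected, $(2k{-}1)$-parallelisable manifold of dimension $4k-1\ge7$ becomes Ricci positive after connected sum with a suitable homotopy sphere. Apart from the top and bottom degrees, such a manifold has homology in two degrees only. Our first theorem allows homology in about a third of all degrees.

\medskip
\noindent{\bf Theorem A.} {\it Let $M^n$, $n\ne126$, be closed, $\lfloor n/2\rfloor$-parallelisable and $c$-connected, where
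\[ n/3+\log_2n+9\le c\le (n-3)/2. \]
There is a homotopy sphere $\Sigma$ such that $M\sharp\Sigma$ admits a metric of positive Ricci curvature if and only if $\wh A(M)=0$.}
\medskip

The condition on the $\wh A$-genus is empty unless $4$ divides $n$. The logarithm comes from the tangent bundle, and disappears when this is stably trivial.

\medskip
\noindent{\bf Theorem B.} {\it Let $M^n$, $n\ne30,62,126$, be closed, stably parallelisable and $c$-connected, where $n/3+2\le c\le(n-3)/2$. Then $M\sharp\Sigma$ admits a metric of positive Ricci curvature for some homotopy sphere $\Sigma$.}
\medskip

Since $c$ can always be decreased, the upper bound on $c$ only excludes low dimensions. A permitted value of $c$ exists for all $n\ge107$ in Theorem A and all $n\ge23$ in Theorem B. Dimensions $30$, $62$ and $126$ are omitted because of the Kervaire invariant. They are included in the following bordism version, which involves no homotopy sphere.

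\medskip
\noindent{\bf Theorem A$'$.} {\it Let $M^n$ be closed and $c$-connected, with $c\le(n-3)/2$. Then $M$ admits a metric of positive Ricci curvature in each of the following cases:
\begin{enumerate}
\item $c\ge n/3+2$, and $M$ bounds a parallelisable manifold;
\item $c\ge n/3+\log_2n+9$, and $M$ bounds a $\lfloor(n-1)/2\rfloor$-parallelisable manifold;
\item $c\ge3n/7+\log_2n+4$, and $M$ bounds a $c$-parallelisable manifold.
\end{enumerate}}
\medskip

All three theorems are deduced by surgery from a statement about handlebodies. Throughout the paper, $N=n+1$.

\medskip
\noindent{\bf Theorem C.} {\it Let $W$ be obtained from $D^N$ by attaching handles with indices between $k$ and $h$, where $k\le N/2\le h$. Suppose that
\[ 3h\le4k-2\log_2N-30, \]
or that $W$ is parallelisable and $3h\le4k-9$. Then $\partial W$ admits a metric of positive Ricci curvature.}
\medskip

One would like to remove the homotopy sphere and the parallelisability hypothesis from Theorem A. We do neither. The first would include deciding which exotic spheres are Ricci positive. The threshold $n/3$ is where double points cease to control embeddings, and we do not claim that it reflects an obstruction to curvature.

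The proof of Theorem C runs as follows. If $\partial(X\times D^3)$ has an $O(3)$-invariant Ricci positive metric, we show that it still has one after submanifolds of codimension at least three are deleted from $X$. A general $W$ is not of the form $X\times D^3$, and in our range the discrepancy is measured by a double point class. We realise any such class by a family of Hopf links $S^7\sqcup S^7\subset S^{15}$, whose monodromy may interchange the two components. The complement of this family in $S^n$ carries a suitable Ricci positive metric, and the remainder of the construction is $O(3)$-invariant. A second model realises the tangent bundle of $W$. We then cut $W$ out of the boundary connected sum of the two models.

Sections \ref{gluing} and \ref{weighted} contain the geometry. Section \ref{double} treats double points, Section \ref{models} constructs the two models, and Section \ref{proofs} proves the theorems.

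\subsection{Geometric background}\label{background}

Ricci positive surgery goes back to Sha and Yang \cite{SY}. Wraith \cite{Wr2} allowed arbitrary framings, and obtained metrics on boundaries of treelike plumbings \cite{Wr1}. Crowley and Wraith \cite{CW1} showed that these include the boundaries of all handlebodies in Theorem C with $k=h=N/2$ even. In dimensions $4k+1$ they treated highly connected manifolds with torsion-free homology, and later obtained $2$-positive Ricci curvature in the presence of torsion \cite{CW2}. Our theorems make no assumption on torsion.

Burdick \cite{Bu1,Bu2} developed Perelman's work \cite{Pe} into the theory of core metrics. Reiser extended Ricci positive surgery to more general plumbings \cite{Re1,Re2} and constructed core metrics on fibre bundles \cite{Re3}. These results give many examples which are not highly connected, but require a bundle or plumbing description. We know of no published existence theorem, under hypotheses of connectivity and parallelisability alone, in which the connectivity is a fixed fraction of the dimension below one half. For recent progress on exotic spheres see \cite{GG}.

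Several of our tools adapt known ideas. Lemma \ref{neck} is a form of the necks of Perelman, Colding and Naber \cite{CN}, and Burdick, and Lemma \ref{sum} adapts Perelman's docking station. Section \ref{weighted} uses the Sha--Yang principle that a small sphere factor can compensate for negative curvature. We express this through Bakry--\'Emery curvature, whose behaviour under surgery was studied by Reiser and Tripaldi \cite{RT}. Core metrics on products of spheres are known \cite{Bu2,Re3}, but we need one which is invariant under interchanging the factors. The topology rests on Haefliger's theory as treated in \cite{GW,HQ,KW}, on Wall's thickenings \cite{Wa}, and on Mahowald's method \cite{Ma} for the geometric dimension estimates of \cite{BM}.

\section{Gluing and connected sums}\label{gluing}

This section collects the gluing results we need, and constructs the symmetric core metric on $S^7\times S^7$.

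An \emph{isotopy} of metrics is a smooth path of Ricci positive metrics. Second fundamental forms are taken with respect to the outward normal, and \emph{convex} means that this form is positive definite. A metric on a manifold with boundary is \emph{admissible} if it doubles smoothly, and both it and the induced boundary metric are Ricci positive. A \emph{core} is a Ricci positive manifold whose boundary is a convex round sphere. The constructions in this section and the next respect compact groups of symmetries of the data, since every choice is canonical or can be averaged.

\subsection{Necks}

We use Perelman's gluing theorem \cite{Pe}. If two Ricci positive manifolds are glued by an isometry of boundary components, and the sum of the second fundamental forms is positive definite, then the metric can be smoothed near the seam, keeping $\Ric>0$. The smoothing takes place in the normal variable and is equivariant. We also use the following well-known deformation; compare \cite{Wr3}.

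\begin{Lemma}\label{local}
Let $g$ be Ricci positive, and let $g'$ be a Ricci positive metric near a closed submanifold $F$, with the same $1$-jet as $g$ along $F$. Then an isotopy supported near $F$ makes $g$ equal to $g'$ near $F$.
\end{Lemma}

\begin{proof}
Let $r$ be the distance from $F$. Use $g+\tau\chi(r)(g'-g)$, $0\le\tau\le1$, where $\chi$ is a logarithmic cut-off with small support and with $|r\chi'|+|r^2\chi''|$ small. Its $2$-jets are close to the segments joining the $2$-jets of $g$ and $g'$ along $F$. On these segments the Ricci tensor is affine.
\end{proof}

\begin{Lemma}\label{neck}
Let $g_s$, $0\le s\le1$, be a path of metrics of equal volume on a closed connected manifold $Y^d$, with $\Ric(g_s)>(d-1)g_s$. For every $\e>0$ there is a Ricci positive metric on $Y\times[0,1]$ with the following ends. One is isometric to $g_0$ and has principal curvatures at least $-1$. The other is isometric to $R^2g_1$, for some $R$, and has principal curvatures at least $(1-\e)/R$. Near both ends the metric is a warped product.
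\end{Lemma}

\begin{proof}
By Moser's argument we may assume that the volume form is independent of $s$. Make the path constant near its ends, and consider
\[ dt^2+f(t)^2g_{\delta\log t},\qquad f(t)=t^{1-\delta^{3/2}},\qquad 1\le t\le e^{1/\delta}. \]
As $\delta\to0$, both $f/t$ and $f'$ tend uniformly to $1$. The shape operator of a slice is $(f'/f)I+E$, with $E$ trace-free and of size $O(\delta/t)$. Hence
\[ \Ric(\partial_t,\partial_t)=-d\,f''/f-|E|^2\ge\delta^{3/2}/t^2. \]
The mixed terms equal $\operatorname{div}E=O(\delta/t^2)$. The tangential part, as an endomorphism, is $t^{-2}(\Ric(g_s)-(d-1)+o(1))$. For small $\delta$ the Ricci tensor is therefore positive definite.
\end{proof}

\begin{Corollary}\label{glue}
Let $V$ be admissible, with boundary metric isotopic to $g$. Then $V$ has a Ricci positive metric with convex boundary isometric to $g$ and a collar of the form $dt^2+f(t)^2g$. In particular, the union of two admissible manifolds with isotopic boundary metrics is Ricci positive.
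\end{Corollary}

\begin{proof}
A small conformal change makes the boundary convex without changing its metric. Normalise the volumes along the isotopy, scale it and $V$ by a small factor, and attach the neck of Lemma \ref{neck}.
\end{proof}

We shall twice use the following observation. Suppose that a Ricci positive metric on a sphere is doubly warped over an interval, with both warping functions concave. Then linear interpolation of these functions with sine and cosine is an isotopy to a round metric.

\subsection{Equivariant connected sums}

Let $X$ be a manifold whose boundary is divided into a \emph{face} $P$, possibly empty, and a non-empty \emph{free boundary} $\partial_1X$, meeting along a corner. Let $\rho\ge0$ be a defining function for $\partial_1X$. For $q\ge2$ define subsets of $X\times\R^{q+1}$ by
\[ S_q(X)=\{|y|^2=\rho(x)\},\qquad D_q(X)=\{|y|^2\le\rho(x)\}. \]
Thus $\partial S_q(X)=S_q(P)$ and $\partial D_q(X)=S_q(X)\cup D_q(P)$. Up to corners, $D_q(X)$ is $X\times D^{q+1}$.

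Metrics on $S_q(X)$ are always assumed $O(q+1)$-invariant. Away from the fixed set they have the form $g+w^2ds_q^2$. The mixed Ricci curvatures vanish, and the horizontal and vertical ones are
\begin{equation}\label{warp}
\Ric_q(g,w):=\Ric_g-q\frac{\nabla^2w}{w}\qquad\text{and}\qquad(q-1)\frac{1-|dw|^2}{w^2}-\frac{\Delta w}{w}.
\end{equation}

\begin{Lemma}\label{sum}
Let $V=S_q(X)$ be admissible, let $x$ be an interior fixed point, and let $G\subset O(q+1)$ be compact. Let $C$ be a $G$-invariant core whose boundary is the sphere of the representation $T_xV$. Replacing a disc about $x$ by $C$ gives a manifold with a $G$-invariant admissible metric, whose boundary metric is isotopic to that of $V$.
\end{Lemma}

\begin{proof}
By Lemma \ref{local} we may assume that $V$ has constant curvature $1$ on a ball of radius $2r_0$ about $x$. For $\lambda\ge0$ replace $w$ by
\[ F(w)=w(1+\lambda w^2)^{-\e/2}. \]
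This gives a smooth metric. The function $F$ is concave, $F\le w$, and $wF'/F\in[1-\e,1]$. Consequently
\[ -\frac{\nabla^2F(w)}{F}\ge-\frac{wF'}{F}\,\frac{\nabla^2w}{w},\qquad\frac{1-F'^2|dw|^2}{F^2}\ge\frac{1-|dw|^2}{w^2}. \]
The tensor $\nabla^2w/w$ is bounded, being part of the curvature tensor. So for small $\e$ the new metric is admissible for every $\lambda$. We also require $\e<\sin^2r_0$.

Let $g_\lambda$ be the metric induced on the sphere $S^d$ of radius $r_0$ about $x$. The principal curvatures of this sphere are at most $\cot r_0$. The same inequalities, applied to the round metric $g_0$, give
\[ \Ric(g_\lambda)\ge(d-1)(1-\e)\sin^{-2}r_0>(d-1)\mu^2 \]
for some $\mu>\cot r_0$ independent of $\lambda$. The volume of $g_\lambda$ decreases to zero as $\lambda\to\infty$.

Scale the metrics $\mu^2g_{\lambda'}$, $0\le\lambda'\le\lambda$, down to the volume of $\mu^2g_\lambda$, and apply Lemma \ref{neck}. One end of the neck is a round sphere whose radius tends to zero as $\lambda\to\infty$. For large $\lambda$ a rescaled copy of $C$ can therefore be glued to it. After rescaling, the other end is isometric to $g_\lambda$ and has principal curvatures greater than $\cot r_0$. It can be glued to the complement of the ball of radius $r_0$.
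\end{proof}

\subsection{A symmetric core}

\begin{Lemma}\label{core}
The complement in $S^7\times S^7$ of an open disc about a diagonal point has a core metric invariant under $(O(7)\times O(7))\rtimes C_2$, where $C_2$ interchanges the factors.
\end{Lemma}

\begin{proof}
Give each factor a metric $dx_i^2+f(x_i)^2ds_6^2$ of positive curvature, with $f$ even and $f(x)=\kappa e^{-x^2/2}$ for $|x|\le0.9$. The constant $\kappa$ will be small. Remove the disc $\{x_1<0,\ x_2<0\}$. What remains has totally geodesic boundary, apart from a corner of angle $3\pi/2$, which we straighten.

Use polar coordinates in the $(x_1,x_2)$-plane, with $-\pi/2\le\theta\le\pi$. Choose a smooth function $b$ with $0\le b'\le1$, equal to $4/9$ on $[0,0.01]$ and to $1$ on $[0.6,\infty)$. Then $b(t)\ge t+0.4$ for $t\le0.6$. Let $v=\frac12\chi(r)r^2\cos2\theta$, where the cut-off $\chi$ vanishes near $0$ and equals $1$ for $r\ge0.01$, and $|dv|\le0.1$ for $r\le0.01$. On $r^2\le0.6$ use the metric
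\[ g+\kappa^2u_1^2ds_6^2+\kappa^2u_2^2ds_6^2,\qquad g=\frac{dr^2}{b(r^2)}+r^2d\theta^2,\qquad\log u_{1,2}=-\frac{r^2}4\mp\frac v2. \]
It joins the product metric smoothly and has the required symmetry. Near $r=0$ the metric $g$ is a flat half-plane and the $u_i$ are radial, so the total metric doubles smoothly.

The Gauss curvature of $g$ is $-b'(r^2)$, and $\nabla^2(r^2/2)\ge bg$. The horizontal Ricci tensor is therefore
\[ -b'g+6\left(\nabla^2\frac{r^2}2-\frac{r^2dr^2+dv^2}2\right)\ge\bigl(-1+6(b-r^2-0.01)\bigr)g>0. \]
The vertical Ricci curvatures are positive for small $\kappa$.

The boundary is a doubly warped sphere. Its warping functions are concave where $r\ge0.01$, and at each such point one of them is strictly concave. Where $r\le0.01$ and $\kappa$ is small, Ricci positivity amounts to
\[ \sum_i\bigl((\log u_i)''+((\log u_i)')^2\bigr)<0, \]
with derivatives taken in arc length. This inequality holds, and is a convex condition on the $\log u_i$. It is also satisfied by a symmetric concave smoothing of the $C^{1,1}$ pair obtained by setting $\chi=1$. Interpolating the logarithms gives an isotopy to a metric with concave warping functions, and hence to a round metric. Now apply Corollary \ref{glue}.
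\end{proof}

\section{Weighted metrics}\label{weighted}

Here we pass between metrics on $S_q(X)$ and metrics on $X$, and use this passage to modify $X$ along submanifolds.

A \emph{weighted metric} on $X$ is a metric $g$ together with a positive function $u$, such that $\partial_1X$ is convex and $\Ric_q(g,u)>0$. We also require that the pair doubles smoothly across the face $P$, and that its restriction to $P$ satisfies $\Ric_q>0$.

\subsection{Capping the free boundary}

\begin{Lemma}\label{cap}
A weighted metric $(g,u)$ on $X$ gives, for all small $\kappa$, an admissible metric on $S_q(X)$ which equals $g+\kappa^2u^2ds_q^2$ outside a small collar of $\partial_1X$.
\end{Lemma}

\begin{proof}
Let $d$ be the distance to $\partial_1X$. Choose a smooth function $\varrho$ with $\varrho(0)=0$, $\varrho=1$ on $[1,\infty)$, and $-\varrho''\ge\varrho'>0$ on $[0,1)$. Put $\omega(d)=\sqrt{\varrho(d/\delta)}$ and $w=u\omega$. Then $-\omega''\ge\omega'/\delta$, so
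\[ -\frac{\nabla^2w}w\ge-\frac{\nabla^2u}u+\frac{\omega'}\omega\left(\frac{\nabla d\otimes\nabla d}\delta-\nabla^2d-2\,\nabla d\odot\nabla\log u\right). \]
By convexity the bracket is positive definite for small $\delta$. Hence $\Ric_q(g,w)>0$. The same computation shows that the defining function $\rho=w^2$ is strictly concave near $\partial_1X$.

Near $\partial_1X$ use the metric induced on the hypersurface $\Psi=|y|^2-\kappa^2\rho=0$ in $X\times\R^{q+1}$. Here $|\nabla\Psi|^2\le C\kappa^2(\rho+\kappa^2)$. All principal curvatures are at least $c_0\kappa^2/|\nabla\Psi|$, and $q\ge2$ of them equal $2/|\nabla\Psi|$. The Gauss equation gives
\[ \Ric\ge-C+c_1/(\rho+\kappa^2), \]
with positive constants independent of $\kappa$. For small $\kappa$ this is positive on a fixed collar.

The induced metric is $g+\kappa^2dw^2+\kappa^2w^2ds_q^2$. Beyond this collar cut off the term $\kappa^2dw^2$ by a function of $d$. Positivity for small $\kappa$ then follows from \eqref{warp}. The same estimates apply over $P$.
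\end{proof}

\begin{Lemma}\label{open}
Given an admissible metric on $S_q(X)$, there is a weighted metric on $X$ for which the metrics of Lemma \ref{cap}, with $\delta$ and then $\kappa$ small, are isotopic to the given one through admissible metrics.
\end{Lemma}

\begin{proof}
We work on the double and on the boundary simultaneously. The fixed set $F$ is totally geodesic, and invariance forces its normal connection to be trivial. By Lemma \ref{local} we may assume that on a small tube $t\le t_1$ about $F$ the metric is
\[ (1-\Lambda t^2)^2g_F+dt^2+\sin^2t\,ds_q^2, \]
with $\Lambda$ large compared with the curvature of $F$. Deleting $\{t<t_1/3\}$ from the orbit space leaves a copy of $X$ with convex free boundary. With $u=w$, this is the weighted metric.

Consider the metrics which equal $g+\kappa^2w^2ds_q^2$ outside the tube, with $\kappa\le1$, and inside it have the form
\[ \alpha(\tau)^2g_F+d\tau^2+\beta(\tau)^2ds_q^2,\qquad0\le\tau\le T\le t_1,\qquad\alpha''<-\Lambda,\quad\beta''\le0. \]
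The boundary conditions force $-2\Lambda t_1\le\alpha'\le0$ and $0<\beta'\le1$. For small $t_1$, the doubly warped product formulas show that all these metrics are Ricci positive. For fixed $(\kappa,T)$ the conditions on $(\alpha,\beta)$ are convex. Starting from the given metric, we can make $\kappa$ small and then decrease $T$ to any value in $[t_1/2,t_1]$, staying in this class.

The metric of Lemma \ref{cap} belongs to the class, with $T$ close to $2t_1/3$. Indeed, $\omega\sin t$ is strictly concave for small $\delta$, so $\beta$ is concave. Moreover $\alpha''=-2\Lambda(t_\tau^2+t\,t_{\tau\tau})$. On the hypersurface $t_{\tau\tau}\ge0$, and $t_{\tau\tau}$ has order $\kappa^{-2}$ wherever $t_\tau^2\le2/3$. Elsewhere $t_\tau\to1$ and $t_{\tau\tau}\to0$ as $\kappa\to0$. Thus $\alpha''<-\Lambda$, and linear interpolation completes the isotopy.
\end{proof}

\begin{Proposition}\label{fill}
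If the closed manifold $S_q(P)$ has a Ricci positive metric, then $D_q(P)$ has an admissible metric whose boundary metric is isotopic to it.
\end{Proposition}

\begin{proof}
Take the weighted metric $(g,u)$ on $P$ from Lemma \ref{open}. On $P\times[0,1]$ use the metric $(1+\e^2\theta^2)^2g+d\theta^2$ and the weight $(1-\e\theta^2)u$. Then $\Ric_q(\partial_\theta,\partial_\theta)=2q\e+O(\e^2)$ and the mixed terms are $O(\e)$, so $\Ric_q>0$ for small $\e$.

The hypersurface $\theta=1$ is convex, and so is $\rho=\e'\theta^2$ for small $\e'>0$. Rounding the corner between them gives a weighted manifold $X$ with face $P$. It is diffeomorphic to $\{0\le\theta\le\rho\}$, so $S_q(X)\cong D_q(P)$. Apply Lemmas \ref{cap} and \ref{open}.
\end{proof}

\subsection{Deleting submanifolds}

Fix $j\ge0$ and $s\ge3$. Our model near a $j$-dimensional submanifold of codimension $s$ is the metric $\psi(r)^2|dx|^2+dr^2+f(r)^2ds_{s-1}^2$, $x\in\R^j$, with weight $u(r)$. Put $H=j\psi'/\psi+(s-1)f'/f+qu'/u$. The eigenvalues of $\Ric_q$ are
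\begin{gather*}
R_r=-j\frac{\psi''}\psi-(s-1)\frac{f''}f-q\frac{u''}u,\qquad R_x=-\Bigl(\frac{\psi'}\psi\Bigr)'-H\frac{\psi'}\psi,\\
R_\theta=\frac{s-2}{f^2}-\Bigl(\frac{f'}f\Bigr)'-H\frac{f'}f.
\end{gather*}

\begin{Lemma}\label{model}
Put
\[ \lambda=\tfrac14r^{-\alpha},\qquad\psi=e^{\beta\lambda/\alpha},\qquad f=re^{-\beta\lambda/\alpha},\qquad u=e^{-\lambda/\alpha}. \]
If first $\beta>0$ and then $\alpha>0$ are chosen small, then $\Ric_q\ge c_0\lambda/r^2$ on $r\ge1/2$ for some $c_0>0$. The functions $f$ and $u$ can be altered on $r\le1$, keeping $\Ric_q>0$ on $r\ge r_0$, so that $f'(r_0)<0$ and $\psi'(r_0)<0$ for some $r_0\in[1/2,1)$.
\end{Lemma}

\begin{proof}
We have $r\psi'/\psi=-\beta\lambda$, $rf'/f=1+\beta\lambda$, $ru'/u=\lambda$ and $\lambda\le1/2$. Substitution gives
\begin{align*}
r^2R_r&=\lambda\bigl(q(1+\alpha-\lambda)-O(\beta)\bigr),\\
r^2R_x&=\beta\lambda\bigl(s-2-\alpha+\lambda(q+(s-1-j)\beta)\bigr),\\
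r^2R_\theta&=(s-2)(e^{2\beta\lambda/\alpha}-1)-O(\lambda),
\end{align*}
with constants independent of $\alpha$. This proves the first claim.

For the second, let $\chi$ vanish for $r\ge1$ and satisfy $\chi'=-5e^{1/(1-r_0)-1/(1-r)}$ on $[r_0,1)$. Replace $f$ by $fe^\chi$ and $u$ by $ue^{-s\chi}$. Then $R_r$ changes by $(qs-s+1)\chi''-O(|\chi'|)$. As $\chi''=|\chi'|/(1-r)^2$, this is non-negative for $r_0$ close to $1$, independently of $\alpha$. The function $H$ increases, and hence so does $R_x$. Finally $f\to0$ on $[r_0,1]$ as $\alpha\to0$, while the other terms of $R_\theta$ stay bounded. Since $\chi'(r_0)=-5$, we have $f'(r_0)<0$.
\end{proof}

We now transplant the model to a submanifold $J$ of a weighted manifold $(X,g,u_0)$. Choose a tubular neighbourhood which is isometric on normal spaces along $J$, and a connection metric $g_c=g_J+dr^2+r^2ds_{s-1}^2$ on it. Write $\psi_\e,u_\e,\lambda_\e$ for the model functions evaluated at $r/\e$, and put $f_\e=\e f(r/\e)$. Let $\zeta(r)$ be a cut-off equal to $1$ for $r\le r_*$ and to $0$ for $r\ge2r_*$. Define
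\begin{equation}\label{transplant}
g'=g+\zeta\bigl((\psi_\e^2-1)g_J+(f_\e^2-r^2)ds_{s-1}^2\bigr),\qquad u'=u_0u_\e^\zeta.
\end{equation}

Rescale by $1/r$ near a point at distance $r\le r_*$ from $J$. The original data differ from flat data by $O(r)$ in $C^2$, and the perturbation has size $O(\lambda_\e)$. The tensor $\Ric_q$ is a smooth function of $2$-jets, so its mixed second difference is bounded by a multiple of the product of these two sizes. Scaling back,
\[ \Ric_q(g',u')=\Ric_q(g,u_0)+\Ric_q(\text{model})+O(\lambda_\e/r), \]
uniformly in $\e$. By Lemma \ref{model} this is positive for $r\le r_*$, if $r_*$ is small. Having fixed $r_*$, we get positivity on $r\ge r_*$ by taking $\e$ small.

\begin{Proposition}\label{delete}
Let $S_q(X)$ be admissible. Let $X'$ be obtained from $X$ by successively deleting open tubular neighbourhoods of neat submanifolds of codimension at least three, disjoint from the face. Then $S_q(X')$ has an admissible metric whose boundary metric is isotopic to that of $S_q(X)$.
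\end{Proposition}

\begin{proof}
By Lemmas \ref{open} and \ref{cap}, it suffices to show that one deletion preserves the existence of a weighted metric, without change near the face. Arrange that $J$ meets $\partial_1X$ orthogonally, and choose the tubular neighbourhood compatibly with $\partial_1X$. Use \eqref{transplant} with the altered model, and delete $\{r<\e r_0\}$. For small $\e$ the new boundary is convex.

After rescaling, $\partial_1X$ is $O(r)$-close to a hyperplane which is totally geodesic in the model. Its second fundamental form has therefore changed by $O(\lambda_\e)$. To restore convexity, multiply the metric by
\[ \exp\bigl(-C\zeta\lambda_\e\,r\,\eta(d/r)\bigr). \]
Here $d$ is the distance to $\partial_1X$, the function $\eta$ has compact support with $\eta(0)=0$ and $\eta'(0)=1$, and $C$ is large. After rescaling this change has size $O(r\lambda_\e)$, so it is absorbed in the error term above on decreasing $r_*$. Finally, round the corner between the two convex parts of the boundary.
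\end{proof}

\subsection{Fibrewise replacement}

Write $D^n=S_q(X)$, where $X$ is half of an $(n-q)$-disc, with the dividing disc $P$ as its face. Let $J\subset X\setminus\partial_1X$ be a submanifold of codimension $s\ge3$, with $\partial J=J\cap P$ and normal bundle $\nu$. Let $\mathcal E\to J$ be a fibre bundle with fibrewise boundary $S(\nu)\times S^q$. Suppose that its fibres carry a smooth family of Ricci positive metrics, all with the same convex collar
\[ dt^2+f_0(t)^2(ds_{s-1}^2+ds_q^2),\qquad t\le0,\quad f_0(0)=1. \]
Assume that these data double smoothly across $P$.

\begin{Proposition}\label{replace}
The manifold $V$ obtained from $D^n$ by replacing $D(\nu)\times S^q$ with $\mathcal E$ has an admissible metric. If a compact group acts orthogonally on $P$ and compatibly on the data over $\partial J$, the boundary metric can be chosen invariant. If $\partial J=\emptyset$, the boundary metric is isotopic to a round one.
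\end{Proposition}

\begin{proof}
Make $X$ half of a convex spherical cap, with $u_0=1$. Use the unaltered model on $r\ge1$. Put $\delta=f(1)$, and give $S^q$ the radius $\kappa u(r)$, where $\kappa u(1)=\delta$. Then $\kappa u\le\delta r$, and $\delta\to0$ as $\alpha\to0$. The Ricci curvature along $S^q$ is at least $(\delta^{-2}-C)/r^2$, with $C$ independent of $\alpha$, so it is positive.

At $r=1$ attach $\R^j\times\mathcal E_z$, with the fibre $\mathcal E_z$ scaled by $\delta$. We must extend $\psi$ over it. Choose functions $v_z$ on $\mathcal E_z$, depending smoothly on $z$, with $\Delta v_z<0$ and $v_z=-t$ near the boundary. One such choice is a regularised minimum of $-t$ and a small multiple of the solution of $\Delta v=-1$ with boundary value $1$. Set $\psi=\psi(1)(1+\eta v_z)$. For small $\eta>0$ the resulting metric on $\R^j\times\mathcal E_z$ is Ricci positive.

For $\alpha$ and then $\eta$ small, all three warping functions have a strictly concave corner at $r=1$. Rounding these corners, which is the warped product case of Perelman's theorem, gives a compact family of Ricci positive models. The choices can be made to work for $j$ and $j-1$ at once.

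Now apply \eqref{transplant}, with fibre radius $\e\kappa u'$. Between $r=3\e$ and $r=2\e$ cut off the error $g-g_c$. Further in, use $\psi^2g_J$ horizontally and $\e^2$ times the model metric on the fibres, with a connection on $\mathcal E$ extending that on $\nu$. After rescaling by $1/\e$, this region converges locally to the models, uniformly in $z$. It is therefore Ricci positive for small $\e$. Close up at $\partial_1X$ by Lemma \ref{cap}.

The construction doubles smoothly, and on $\partial V$ it is the same construction with $j-1$ in place of $j$. This gives admissibility and invariance. If $\partial J=\emptyset$, the boundary is a doubly warped sphere with concave warping functions.
\end{proof}

\section{Double points}\label{double}

We recall the double point class of an immersion of codimension zero. We then show that such classes have representatives to which Proposition \ref{replace} can be applied.

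\subsection{The double point class}

Write $\{-,-\}$ for stable homotopy classes of maps, and $\D T=(T\wedge T)_{hC_2}$, regarded as a spectrum. Let $\sigma$ be the sign representation of $C_2$ and $\reg=1+\sigma$ the regular representation. We use the same letters for the bundles associated to a double cover.

For an $N$-manifold $U$ put $\wh U=U/\partial U$, and let $\pi\colon\wh U\to S^N$ be the collapse onto a disc. An immersion $f\colon U\to\operatorname{int}U'$ of $N$-manifolds induces a stable map $f^!\colon\wh U'\to\wh U$, Atiyah dual to $U^{-TU}\to U'^{-TU'}$.

For generic $f$, the unordered pairs of distinct points with the same image form an $N$-manifold $Z(f)$ with corners. It immerses in $U'$, and it maps to $\D\wh U$ with its boundary sent to the base point. The Pontrjagin--Thom construction gives a regular homotopy invariant
\[ \mu(f)\in\pi_0\bigl(U'^{-TU'}\wedge\D\wh U\bigr)=\{\wh U',\D\wh U\}. \]
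A double point of a composite $gf$ is either a double point of $f$, or is mapped by $f$ to a double point of $g$. Hence
\begin{equation}\label{composite}
\mu(gf)=\mu(f)\circ g^!+\D(f^!)\circ\mu(g).
\end{equation}

The next lemma is a form of Haefliger's embedding theorem.

\begin{Lemma}\label{haefliger}
Suppose that $U$ is simply connected and has handles of index at most $h$, where $2h\ge N$ and $3h\le2N-4$. Let $U'$ be $(2h-N+1)$-connected.
\begin{enumerate}
\item The map $\pi^*\colon\pi_N\D\wh U\to\{\wh U',\D\wh U\}$ is bijective.
\item If $\mu(f)=0$, then $f$ is homotopic to an embedding.
\end{enumerate}
\end{Lemma}

\begin{proof}
The spectrum $\D\wh U$ has no cells below dimension $2N-2h$. By duality, $\wh U'$ is stably built from its top cell and cells of dimension at most $2N-2h-2$. This proves (1).

For (2), consider the space of maps $f$ equipped with an equivariant homotopy from $f\times f$ to a strictly isovariant map. By \cite[Corollaries 2.5 and 4.3]{GW}, whose disjunction input is proved in \cite{GK}, the space of embeddings maps to it by a $(2N-3h-3)$-connected map. Let $C\subset U\times U$ be the complement of a small open tube about the diagonal, with frontier $\partial_0C$. It suffices to deform $(f\times f)|_C$ equivariantly off the diagonal of $U'$, relative to $\partial_0C$.

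This is a section extension problem over $C/C_2$ with $(N-2)$-connected fibre. The relative cohomological dimension is at most $2h\le2N-3$, so the stable Euler class is the only obstruction \cite[\S3]{KW}. Poincar\'e duality and the complement formula \cite[\S\S4--5]{KW} identify it with the invariant of \cite{HQ}. This is the bordism class of $Z(f)$, relative to its boundary, in the space $E$ of pairs $\{x,y\}\in C/C_2$ with a path from $f(x)$ to $f(y)$. The tangential structure is $T_xU+T_yU-TU'\otimes\sigma$, which $df$ identifies with $TU'$ at the midpoint of the path.

The class $\mu(f)$ is the image of this invariant under $E\to U'\times(U\times U)_{hC_2}$. Replacing $C/C_2$ by $(U\times U)_{hC_2}$ adds relative cells of dimension at least $2N-h>N+1$. After this replacement the map has fibre $(\Omega U')^2$, which is $(2h-N)$-connected. The relative cells of the base have dimension at least $2N-2h$. The map is therefore injective on relative bordism in degree $N$.
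\end{proof}

\subsection{Good representatives}

Let $L$ be a finite complex with a base point and further cells of dimension at least $a\ge1$. Put $b=N-16$. A \emph{cycle} consists of a closed $b$-manifold $B$, a double cover $\wt B$ with involution $\tau$, an identification of the stable normal bundle of $B$ with $8\reg$, and a map $\psi\colon\wt B\to L$.

The spectrum $\D(\Sigma^8L_+)$ is the Thom spectrum of $8\reg$ over $(L\times L)_{hC_2}$, and $L$ is a stable retract of $L_+$. So every element of $\pi_N\D(\Sigma^8L)$ is represented by a cycle. We write this element as $\D(\psi)[B]$, where $[B]\in\pi_N\D(\Sigma^8\wt B_+)$. It depends only on the part of the cycle where both $\psi$ and $\psi\tau$ avoid the base point.

\begin{Lemma}\label{cycle}
If $2a\le b\le3a$, every element of $\pi_N\D(\Sigma^8L)$ is represented by a cycle with the following properties.
\begin{enumerate}
\item $\wt B$ is $(a-1)$-connected.
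\item $(\wt B,\psi)$ is framed null-bordant over $L$.
\item $B$ embeds with normal bundle $\reg+1$ in a $(b+3)$-dimensional handlebody $Z$ with handles of index at most $a$. The double cover extends over $Z$, and the stable normal bundle of $Z$ is compatibly identified with $7\reg$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Start with any representative $B_0$. Let $\Pi$ be the $(b-a)$-skeleton of a triangulation of $\wt B_0$, in general position with respect to $\tau\Pi$. Then $\Pi\cap\tau\Pi$ has dimension at most $b-2a\le a$. Its image in $B_0$ misses the $(b-a-1)$-skeleton of a generic triangulation. It therefore lies in the interior of a codimension zero handlebody $Z_0\subset B_0$ with handles of index at most $a$.

Choose a generic function $\varphi$ on $\wt B_0$ which is positive on $\Pi$, and for which $\{\varphi\ge0,\ \varphi\tau\ge0\}$ lies over the interior of $Z_0$. The complement of $\Pi$ retracts to an $(a-1)$-complex, so we may assume that $\psi$ sends $\{\varphi\le0\}$ to the base point. Define
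\[ \wt B_1=\{(x,s_1,s_2)\in\wt B_0\times\R^2: s_1^2=\varphi(x),\ s_2^2=\varphi(\tau x)\}, \]
with involution $(x,s_1,s_2)\mapsto(\tau x,s_2,s_1)$. Map it to $L$ by $\psi(x)$ where $s_1\ge0$, and to the base point where $s_1\le0$.

The quotient $B_1$ is the transverse zero set of a section of $\reg$ over a disc bundle $Z_1$ of $\reg\to Z_0$. It thus inherits a normal structure, which agrees with that of $B_0$ on $\{s_1,s_2>0\}$. So $B_1$ represents the same element as $B_0$. Replacing the second equation by $s_2^2\le\varphi(\tau x)$ gives the null-bordism in (2).

Since $2a\le b$, surgeries of dimension less than $a$ make the map to $(L\times L)_{hC_2}$ $a$-connected. Their outcome $B$ satisfies (1) and (2). Take the disc bundle of $\reg$ over the trace of these surgeries, and attach it to $Z_1\times[0,1]$ along a tubular neighbourhood of $B_1\subset Z_1\times\{1\}$. This adds handles of index at most $a$, and gives $Z$.
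\end{proof}

\section{Two model handlebodies}\label{models}

The first model in this section realises a prescribed double point class, and the second a prescribed stable tangent bundle. We write $\sharp_B$ and $\natural_B$ for fibrewise connected sum and fibrewise boundary connected sum along $B$.

\subsection{A family of Hopf links}

\begin{Proposition}\label{hopf}
Let $B$ be as in Lemma \ref{cycle}. There are a contractible $(n-2)$-manifold $A$ with face $P$ and a decomposition $S^n=V\cup D_2(P)$, with the following properties.
\begin{enumerate}
\item $V$ and $S_2(A)$ have admissible metrics, which induce isotopic metrics on their common boundary $S_2(P)$.
\item The manifold $W_B=D^N\cup_{D_2(P)}D_2(A)$ is obtained from $D^N$ by attaching a family of handles $\wt B\times D^8\times D^8$. It immerses in a disc with double point class $\D(j)[B]$, where $j\colon\Sigma^8\wt B_+\to\wh W_B$ is given by the cocores.
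\item $P\simeq\Sigma^7\wt B_+$ contains a codimension zero submanifold $P_1\simeq\Sigma^7\wt B$. Under $\Sigma P\simeq W_B\simeq\Sigma^8\wt B_+$, the space $\Sigma P_1$ is stably the fibre of the projection to $S^8$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{The embedding.} The interval bundle $J_Z=\wt Z\times_{C_2}[-1,1]$ has dimension $n-11$, boundary containing $\wt Z$, and stable normal bundle $3\reg+3\sigma$. Its spine has dimension at most $a+1$, and $2a\le n-15$. Use immersion theory and general position, shrinking $Z$ towards its spine. We first embed $\wt Z$ in $\R^{n-12}$, inducing its framing, and regard it as lying in $\R^{n-12}\times\R^9=\partial\R^{n-2}_+$. We then extend this to an embedding of $J_Z$ in $\R^{n-2}_+$, a product near $\wt Z$, which induces the given normal structure $3\reg+3\sigma$.

Thus $J=\wt B\times_{C_2}[-1,1]$ is neatly embedded with normal bundle $4\reg+3\sigma+1$, of rank $12$. Let $G_1$ and $G_2$ be copies of $O(3)$ acting on the two halves of the summand $3\reg=\R^3\oplus\R^3$ normal to $J_Z$. Along $\partial J$ these are constant coordinate directions, so $G_1\times G_2$ acts linearly on $\partial\R^{n-2}_+$, fixing $\partial J$.

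\emph{The metrics.} Regard $(G_1\times G_2)\rtimes C_2$ as a subgroup of $O(12)$. At a point of $\{0\}\times S^2$, the tangent space of $D^{12}\times S^2$ is $7\reg$. Lemmas \ref{sum} and \ref{core}, followed by Corollary \ref{glue}, give an invariant Ricci positive metric on
\[ (D^{12}\times S^2)\,\sharp\,(S^7\times S^7) \]
with a collar as in Proposition \ref{replace}. Apply that proposition, with $q=2$, to the associated flat bundle over $J$. We obtain an admissible metric on $V=D^n\,\sharp_J\,(S^7\times S^7)$. The metric on its boundary
\[ Y=S^{n-1}\,\sharp_{\wt B}\,(S^7\times S^7) \]
is invariant under $G_1\times G_2$.

Over its orbit space, $Y$ is given by equations $|y_1|^2=\rho_1$ and $|y_2|^2=\rho_2$, where $G_i$ acts on $y_i\in\R^3$. Define $Y_1$, $Y_2$ and $Y_{12}$ by replacing the first, the second, or both equations by inequalities $|y_i|^2\le\rho_i$. Put $P=Y/G_1$ and $A=Y_2/G_1$. Then
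\[ Y=S_2(P),\qquad Y_1=D_2(P),\qquad Y_2=S_2(A),\qquad Y_{12}=D_2(A). \]
Proposition \ref{fill}, applied $G_1$-equivariantly to the action of $G_2$, gives the metric on $Y_2$ required in (1).

\emph{The topology.} These three operations turn $S^{n-1}$ into discs, and turn $S^7\times S^7$ into $D^8\times S^7$, $S^7\times D^8$ and $D^8\times D^8$. Hence $Y_1=D^n\,\natural_{\wt B}\,(D^8\times S^7)$, and $Y_{12}$ is a collar on $Y_1$ with $\wt B\times D^8\times D^8$ attached along these solid tori. In particular $Y_{12}$ and $A$ are contractible.

Over a point of $B$, the manifold $V\cup Y_1$ contains a cylinder on $S^7\times S^7$, punctured along an arc. As $C_2$ interchanges the factors, different factors are filled in at its two ends. Since
\[ (D^8\times S^7)\cup(S^7\times S^7\times[-1,1])\cup(S^7\times D^8)=S^{15} \]
equivariantly, we have $V\cup Y_1=S^n\,\sharp_B\,S^{15}$. This is the boundary of the disc $D^N\,\natural_B\,D^{16}$, which we use as $D^N$ in the definition of $W_B$. The handles are attached along the Hopf link in each $S^{15}$.

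Form $S^N$ by doubling this disc, and map the handles into the second copy along the two coordinate $8$-discs in each $D^{16}$. This immerses $W_B$ in a proper subset of $S^N$. The double point manifold is $(\wt B\times D^8\times D^8)/C_2$. Contracting the core coordinates shows that it represents $\D(j)[B]$, up to a fixed automorphism of the representation $8\reg$ arising from the choice of coordinates. We compensate for this automorphism in the normal structure of $Z$ before choosing the embedding. This proves (2).

Finally, $P$ is obtained from $D^{n-3}$ by attaching $\wt B\times D^7\times D^5$ along a family of small unknotted $6$-spheres normal to $\wt B$. The framed submanifold $\wt B\subset S^{n-4}$ comes from $\R^{n-12}$ by adding eight constant directions, and we may place these spheres in seven of them. Let $P_1$ be the union of the handles with a neighbourhood of $D^{n-12}\times S^6$. Then $P_1\simeq\wt B*S^6$. The composite $P_1\to P\to D^7/S^6$ factors through $D^7$, and $P_1\to P$ is a homology isomorphism above degree $7$. This proves (3).
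\end{proof}

\subsection{Realising the tangent bundle}

Let $W$ be as in Theorem C. By Freudenthal's theorem, a finite spectrum with cells in dimensions between $i\ge1$ and $2i$ is the suspension spectrum of a complex with the same cells. Since $h\le2k-2$, we can write $W\simeq\Sigma K$, where $K$ is itself a suspension and has cells in dimensions between $k-1$ and $h-1$.

\begin{Proposition}\label{tangent}
There is an $(n-2)$-manifold $X_0$, with empty face and connected boundary, such that:
\begin{enumerate}
\item the complement of a disc about a fixed point in $S_2(X_0)$ is an $O(3)$-invariant core;
\item a $(2h-N+3)$-connected neat hypersurface $P_0$ divides $X_0$ into two contractible pieces;
\item for some map $f_0\colon K\to P_0$, the suspension $\Sigma f_0$ is homotopic to an immersion $f\colon W\to W_0:=D_2(X_0)$.
\end{enumerate}
\end{Proposition}

If $W$ is parallelisable we take $X_0$ to be a disc. So assume that $3h\le4k-2\log_2N-30$. Choose integers $t\equiv4$ mod $8$, $r$ odd, and $u$ by
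\[ 2k-h-8\le t\le2k-h-1,\qquad N-h-4\le r\le N-h-3,\qquad u=\lfloor(h-t)/4\rfloor. \]
As $N\ge2k$, the hypothesis gives
\begin{equation}\label{numbers}
t\ge2h-N+2\log_2N+22,\qquad h\le2t-2,\qquad4u\le r,\qquad h\le2r-1.
\end{equation}
Embed $\HP^u$ in $\R^{4u+r}$, with normal bundle $\nu$.

\begin{Lemma}\label{reduce}
Every class $\xi\in\wt{KO}(\Sigma^t\HP^u_+)$ has a clutching function which is an automorphism of $\nu$ over $\HP^u\times S^{t-1}$.
\end{Lemma}

\begin{proof}
We follow the method of \cite{Ma}. Regard $\xi$ as a map $\Sigma^{t-1}\HP^u_+\to O$. The obstruction is the resulting section of the bundle with fibres $O(\nu_z\oplus\R^\infty)/O(\nu_z)$, $z\in\HP^u$. These fibres are $(r-1)$-connected, and $t-1+4u\le2r-2$. The obstruction is therefore an element of $\pi_{t-1}\Gamma$, where $\Gamma$ is the spectrum of stable sections over $\HP^u$.

The $2r$-skeleton of the fibre is $\R P^{2r}/\R P^{r-1}$. In the relevant range $\Gamma$ is filtered by its $4i$-fold desuspensions, $0\le i\le u$. As $r$ is odd, $\pi_{t-1}\Gamma$ is a finite $2$-group, and these layers have cohomology free over the subalgebra generated by $Sq^1$. Adams' vanishing theorem \cite{Ad} says that for such a module, starting in degree $l$, the Adams $E_2$-term vanishes in filtration $s$ and stems below $l+2s-2$. Here $l=r-4u$. Thus every element of $\pi_{t-1}\Gamma$ of Adams filtration $s$ vanishes if $2s>2h-N+5$.

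The obstruction factors through the smash product of $\xi$ with the dual of $\HP^u_+$, so it suffices to bound the filtration of $\xi$ as a stable map. Let $BO\an i$ be the $(i-1)$-connected cover of $BO$. By Bott periodicity $\xi$ factors as
\[ \Sigma^7(\Sigma^{t-8}\HP^u_+)\to\Sigma^7BO\an{t-8}\to\dots\to\Sigma^7BO\to O. \]
For $i\equiv0,1,2,4$ mod $8$, Stong's calculation \cite{St} shows that the mod $2$ cohomology of $BO\an i$ in degrees below $2^{i/2-1}$ is pulled back from $K(\pi_iBO,i)$. In those degrees $BO\an{i+1}\to BO\an i$ is zero on reduced cohomology. Restricting to skeleta of successively larger dimensions, all at most $N$, we see that each such $i$ with $2\log_2N+2<i\le t-9$ contributes one to the filtration. So $2s\ge t-2\log_2N-15\ge2h-N+7$, by \eqref{numbers}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tangent}]
Stably $W\simeq\Sigma^tL'$, for a connected complex $L'$ of dimension at most $h-t$. Since $t\equiv4$ mod $8$, we have $\wt{KO}(W)\cong\wt{KSp}(L')$. By the splitting theorem of Segal and Becker \cite{Se,Be}, every element of $\wt{KSp}(L')$ is pulled back from the reduced Hopf bundle along a stable map $L'\to\HP^\infty$. Such a map deforms into $\HP^u$. So the stable tangent bundle of $W$ is pulled back from some $\xi\in\wt{KO}(\Sigma^t\HP^u_+)$ along a stable map. Let $\gamma$ be the automorphism of $\nu$ provided by Lemma \ref{reduce}.

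Write $S^n=S_{t-1}(D^{N-t})$. The normal bundle of $\HP^u\subset D^{N-t}$ is $\nu\oplus\R^i$, with $i\ge3$. Let $W_0$ be obtained from $D^N$ by attaching a family of $t$-handles along $\HP^u\times S^{t-1}$, with framing twisted by $\gamma$. Then $W_0\simeq\Sigma^t\HP^u_+$. Without the twist $W_0$ would embed in $\R^N$, so its stable tangent bundle is $\xi$, after inverting $\gamma$ if necessary.

The group $O(3)$ acts on three of the trivial normal coordinates, and this exhibits $W_0$ as $D_2(X_0)$. Halving the disc and the handles along an equator of $S^{t-1}$ divides $X_0$ into two contractible pieces, along a hypersurface $P_0\simeq\Sigma^{t-1}\HP^u_+$. With \eqref{numbers} this gives (2). As $h\le2t-2$, the stable map above is represented by the suspension of a map $f_0\colon K\to P_0$. Immersion theory gives (3).

For (1), apply Proposition \ref{replace} $O(3)$-equivariantly, with $q=t-1$ and $J=\HP^u$. The fibre $\mathcal E_z$ is a sphere bundle over $D^t$, identified with $S(\nu_z\oplus\R^i)\times S^{t-1}$ over the boundary by $\gamma$. Choose a family of connections which are trivial near the boundary in this identification. Make $D^t$ a round hemisphere and the sphere fibres uniformly small. The connection metrics are then Ricci positive and have a common product collar. Attaching a fixed neck, as in Corollary \ref{glue}, gives the collar required in Proposition \ref{replace}. We obtain an admissible metric on $\partial W_0$ minus a hemisphere, with boundary isotopic to a round sphere. Corollary \ref{glue} turns it into a core.
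\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We first find $W$ inside the boundary connected sum of the two models, and then deduce the results on closed manifolds.

\subsection{Handlebodies}

We shall use the Stallings--Wall embedding theorem \cite{Wa}. Let $K$ be a finite complex of dimension $i\le m-3$, and let $K\to Q^m$ be a $(2i-m+1)$-connected map to a manifold. Then the map factors, up to homotopy, through a homotopy equivalence onto a codimension zero submanifold $P'\subset\operatorname{int}Q$ with $\pi_1(\partial P')\cong\pi_1(P')$.

\begin{proof}[Proof of Theorem C]
In both cases of the theorem we have
\begin{equation}\label{range}
3h\le2N-9,\qquad2h\le N+k-8,\qquad N-h\ge9.
\end{equation}

\emph{Step 1: the double point class.} Let $f\colon W\to W_0$ be the immersion from Proposition \ref{tangent}. By Lemma \ref{haefliger}(1), $\mu(f)=x\circ\pi$ for some $x\in\pi_N\D\wh W$. Apart from its top cell, $\wh W$ has cells in dimensions between $N-h$ and $N-k$. By \eqref{range} their union is stably $\Sigma^8L$, where $L$ has cells of dimension at least $a=N-h-8$. The top cell does not affect $\pi_N\D\wh W$, and $2a\le N-16\le3a$.

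Lemma \ref{cycle} now gives a cycle $B$ with $x=\D(\psi)[B]$, where we regard $\psi$ as a stable map $\Sigma^8\wt B_+\to\wh W$. Form $W_B$ as in Proposition \ref{hopf}. Define an immersion $g\colon W_0\,\natural\,W_B\to W_0$ by shrinking $W_0$ into its interior and immersing $W_B$ in a disjoint disc. Then
\[ \mu(g)=\D(j)[B]\circ\pi. \]

\emph{Step 2: a map from $W$ to $W_0\,\natural\,W_B$.} For a map $\phi\colon W\to W_B$, form $f+\phi\colon W\to W_0\vee W_B$ using the suspension structure of $W$. Its composite with $g$ is canonically homotopic to $f$. Immersion theory gives an immersion $\Phi\simeq f+\phi$ such that $g\Phi$ is regularly homotopic to $f$. We claim that $\phi$ can be chosen with $\Phi^!j=\psi$.

The tangent bundle of $W_0\,\natural\,W_B$ is pulled back from $W_0$, so the Thom spectrum of its negative is $W_0^{-TW_0}\vee\Sigma^{-N}W_B$. The map $j$ is dual to the projection onto the second summand. Thus $\Phi^!j$ is dual to $\phi\circ\theta$, where
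\[ \theta\colon W^{-TW}\to\Sigma^{-N}W \]
is induced by the pinch map and does not depend on $\phi$. By the Thom isomorphism, $\theta$ is the quotient by the bottom cell. As $W_B$ is simply connected, the dual of $\psi$ equals $\phi\circ\theta$ for a unique stable map $\phi$.

The composite of this $\phi$ with $W_B\to S^8$ is dual to the framed bordism class of $(\wt B,\psi)$, which vanishes by Lemma \ref{cycle}(2). So $\phi$ lifts stably to $\Sigma P_1$. The space $P_1$ is $(N-h-2)$-connected, and $\dim K\le2(N-h-1)-1$. By Freudenthal's theorem $\phi$ is represented by the suspension of a map $\phi_0\colon K\to P_1$. This proves the claim.

\emph{Step 3: cutting out a Ricci positive boundary.} By Lemma \ref{sum} and Propositions \ref{hopf}(1) and \ref{tangent}(1), the manifold $S_2(A\,\natural\,X_0)$ has an admissible metric whose boundary metric is isotopic to that of $V$.

Push a copy of $P$ slightly into $A$, and join it to $P_0$ through the boundary connected sum. This gives a neat hypersurface $Q=P\,\natural\,P_0$ in $A\,\natural\,X_0$, disjoint from the face. The corresponding hypersurface $D_2(Q)$ divides $W_B\,\natural\,W_0$ into two contractible pieces.

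Join $P_1$ and $P_0$ by a thickened arc in $Q$, obtaining a submanifold homotopy equivalent to $P_0\vee P_1$. By \eqref{range} and Proposition \ref{tangent}(2), the map $f_0+\phi_0$ from $K$ to this submanifold is $(2h-N+3)$-connected. As $\dim Q=N-4$, the Stallings--Wall theorem gives a codimension zero submanifold $P'\subset Q$ with $P'\simeq K$, representing this map.

The complement of $P'$ in $Q$ is simply connected, so $Q$ is obtained from $P'$ by attaching handles of index at least two. Their cocores have codimension at least three in $A\,\natural\,X_0$. Delete them in reverse order, and call the result $X$. Put
\[ W'=D^N\cup_{D_2(P)}D_2(X)\subset W_B\,\natural\,W_0. \]
By Proposition \ref{delete} and Corollary \ref{glue}, the boundary $\partial W'=V\cup S_2(X)$ admits a metric of positive Ricci curvature. It is simply connected, as both $V$ and $S_2(X)$ are.

\emph{Step 4: $W'$ is diffeomorphic to $W$.} The manifold $W'$ is the union of two contractible pieces along $D_2(P')$. So $W'\simeq\Sigma K\simeq W$, and the inclusion $\iota$ of $W'$ corresponds to $f+\phi$. By immersion theory there is an immersion $e\colon W\to W'$ which is a homotopy equivalence, and for which $\iota e$ is regularly homotopic to $\Phi$. Since $\iota$ is an embedding, \eqref{composite} gives
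\[ x\circ\pi=\mu(g\iota e)=\mu(e)\circ(g\iota)^!+\D(\Phi^!j)[B]\circ\pi=\mu(e)\circ(g\iota)^!+x\circ\pi. \]
Write $\mu(e)=y\circ\pi$, using Lemma \ref{haefliger}(1). The map $(g\iota)^!$ is compatible, up to sign, with the collapses onto discs. Hence $y\circ\pi=0$ on $\wh W_0$, and the same lemma gives $y=0$.

By Lemma \ref{haefliger}(2), $e$ is homotopic to an embedding in the interior of $W'$. Both boundaries are simply connected, so the complement of its image is a simply connected $h$-cobordism. Therefore $W\cong W'$.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem A$'$]
Let $M=\partial W$ as in the statement. In cases (1) and (2) put $k=\lfloor N/2\rfloor$. Interior surgery makes $W$ $(k-1)$-connected, and keeps it parallelisable in case (1). As $c+1\le k-1$, the pair $(W,M)$ is $(c+1)$-connected. By duality and Smale's theorem on minimal handle decompositions, $W$ is obtained from a disc by attaching handles with indices between $k$ and $h=n-c-1\ge N/2$. Moreover
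\[ 4k-3h\ge3c-n+3. \]
This is at least $9$ in case (1), and at least $2\log_2N+30$ in case (2).

In case (3), surgery makes $W$ $c$-connected. The same argument applies with $k=c+1$ and $h=n-c$, and $4k-3h=7c-3n+4\ge2\log_2N+30$. In each case Theorem C applies.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
The manifolds in question are spin, so $\wh A(M)=0$ is necessary by Lichnerowicz's theorem. In Theorem B it holds automatically. Assume it, and give $M$ a normal $BO\an{\lfloor n/2\rfloor+1}$-structure in the case of Theorem A, or a stable framing in the case of Theorem B. Surgery below the middle dimension gives a bordism to an $(\lfloor n/2\rfloor-1)$-connected manifold $M'$.

If $n$ is odd, $M'$ is bordant to a homotopy sphere, by \cite{KM} and \cite[Theorems 5.2 and 7.1]{CW1}. If $n$ is even, $M'$ is almost parallelisable, and the obstruction to surgery to a homotopy sphere is its signature or its Kervaire invariant \cite{KM}. The signature of an almost parallelisable manifold is a rational multiple of its $\wh A$-genus, so it vanishes. In the dimensions under consideration the Kervaire invariant vanishes by the theorems of Browder and of Hill, Hopkins and Ravenel \cite{HHR}.

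Thus $M\sharp\Sigma$ is null-bordant, with the given structure, for some homotopy sphere $\Sigma$. Theorem A$'$ completes the proof.
\end{proof}

\end{document}
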